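\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\allowdisplaybreaks

\begin{document}

\title[Continuum limit for the Heisenberg antiferromagnet]{Continuum Limit for the Heisenberg Antiferromagnet in its Gibbs State}
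\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equilibrium dynamics of the infinite classical Heisenberg antiferromagnetic chain converges, as the temperature tends to zero, to the $O(3)$ sigma model with Brownian initial data and white noise velocity. The convergence holds for all times, for a general class of nearest-neighbor exchange interactions, and in the presence of an arbitrary weak anisotropy. The limit is a deterministic flow that preserves the continuum Gibbs measure. In the isotropic case, we show further that the spin carried across a point in time $t$ is at least of the Kardar--Parisi--Zhang order $t^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

The classical Heisenberg chain is a Hamiltonian system of unit vectors $S_n\in\Sp$, $n\in\Z$. We study the antiferromagnetic chain, with energy
\begin{align*}
H=\sum_n V(S_n\cdot S_{n+1})+h^2\sum_n U(u_n),\qquad u_n:=(-1)^nS_n .
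\end{align*}
The exchange $V\in C^\infty([-1,1])$ is assumed to satisfy
\begin{align}\label{V}
V(s)>V(-1)\ \text{ for $s>-1$}\qtq{and}V'(-1)=1.
\end{align}
The Heisenberg model proper is $V(s)=s$. The function $U\in C^\infty(\Sp)$ is arbitrary; it accounts for single-ion anisotropy and for staggered fields. The equations of motion are
\begin{align}\label{AF}\tag{AF}
\tfrac{d}{d\tau}S_n=J_n-J_{n-1}+h^2f(u_n),
\end{align}
where $J_n:=V'(S_n\cdot S_{n+1})\,S_n\times S_{n+1}$ and $f(u):=u\times\nabla U(u)$.

The small parameter $h$ is the temperature: we draw the initial data from the unique Gibbs measure $\mu_h\propto e^{-H/h}$. By Picard's theorem in $\ell^\infty$, \eqref{AF} has global solutions. It preserves $\mu_h$, as one sees by freezing the spins outside a large interval and applying Liouville's theorem.

At low temperature, the N\'eel field $u_n$ is a random walk on the sphere with correlation length $h^{-1}$. Following Haldane \cite{H1,H2}, its dynamics on this scale is modeled by the $O(3)$ sigma model, that is, by wave maps $u:\R\times\R\to\Sp$ with a potential:
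\begin{align}\label{WM}\tag{WM}
u\times\bigl(u_{tt}-u_{xx}+\nabla U(u)\bigr)=0 .
\end{align}
Here the role of magnetization is played by $m=u_t\times u$. This identification is the basis of the theory of dynamic scaling for classical antiferromagnetic chains in \cite{BS}; see also \cite{RS}. Our goal is to prove it.

The usual derivation of \eqref{WM} is a gradient expansion, which presupposes that the spins vary smoothly. In thermal equilibrium they do not. The N\'eel field converges to a Brownian path, the magnetization converges to white noise, and nearly all the energy resides at wavelengths comparable to the lattice spacing. At such wavelengths \eqref{AF} is dispersive and bears no resemblance to \eqref{WM}. One has to show that these modes neither damp the long waves nor drive them randomly. The dynamics contains no noise to help with this, and the chain is not believed to be integrable.

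The problem of continuum limits of spin chains in the Gibbs state was formulated for the ferromagnet by Angelopoulos, Killip, and Visan \cite{AKV}. It is the stated motivation for the work of Killip, Ouyang, Visan, and Wu \cite{KOVW}, who obtained the continuum limit of the Ablowitz--Ladik system for $L^2$ data with both a slowly varying and a staggered part. In spin variables, $L^2$ corresponds to finite energy, which is half a derivative smoother than the Gibbs state. Here we reach the Gibbs state for the antiferromagnet. The ferromagnet is not treated in this paper.

Even the meaning of \eqref{WM} is delicate at this regularity. Bringmann, L\"uhrmann, and Staffilani \cite{BLS} constructed wave maps with Brownian data locally in space and time, and identified the lack of a suitable Hamiltonian approximation as an obstacle to proving invariance. For spheres, Brze\'zniak and Jendrej \cite{BJ} obtained subsequential limits in law of a spacetime discretization. Bringmann \cite{B} proved global well-posedness and invariance of the Gibbs measure for compact Lie group targets, a class that does not contain $\Sp$. These works have $U=0$ and do not concern spin chains. We do not use their results; the limiting dynamics is constructed in the course of our proof.

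Let us describe the continuum Gibbs measure $\mu$. Let $\psi>0$ be the ground state of $-\frac12\Delta+U$ on $\Sp$. Then $\mu$ is the law of the pair $(u,\Gamma)$, where $u(x)$ is the stationary diffusion with generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$ and $\Gamma(x)=\int_0^xu\times dW$, with $W$ an independent two-sided Brownian motion in $\R^3$. Thus $m=\Gamma'$ is white noise tangent to the sphere.

Given a solution of \eqref{AF}, we set $\tau=t/(2h)$ and define
\begin{align}\label{fields}
u^h(t,hn):=u_n(\tau),\qquad
\Gamma^h(t,hn):=\sum_{j=0}^{n-1}(S_j+S_{j+1})(\tau)+\int_0^\tau(J_{-1}+J_0)\,d\tau',
\end{align}
interpolating linearly in $x$. For $n<0$, we always read $\sum_{j=0}^{n-1}$ as $-\sum_{j=n}^{-1}$. Spaces of continuous functions carry the topology of locally uniform convergence.

\begin{theorem}\label{T:main}
Let $V$ satisfy \eqref{V}, let $U\in C^\infty(\Sp)$, and let the initial data for \eqref{AF} have law $\mu_h$. As $h\to0$, the pair $(u^h,\Gamma^h)$ converges in law in $C(\R\times\R)$. The limit $(u,\Gamma)$ does not depend on $V$ and has the following properties.
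\begin{enumerate}
\item It is almost surely equal to a measurable function of its initial data.
\item The maps $\Phi_t:(u,\Gamma)|_{t=0}\mapsto\bigl(u(t,\cdot),\Gamma(t,\cdot)-\Gamma(t,0)\bigr)$ preserve $\mu$, which is the law of the initial data. For all $s,t\in\R$, we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost surely.
\item Let $u^\eps$ be the smooth solutions of \eqref{WM} whose data are obtained by mollifying the components of $u_x$ and $m$ in a parallel frame, as in Section~\ref{S:data}. Then $u^\eps\to u$ in probability in $C(\R\times\R)$.
\end{enumerate}
Moreover, if the initial data are coupled so as to converge in probability, then $(u^h,\Gamma^h)$ converges in probability.
\end{theorem}

In particular, dynamic scaling holds with a universal scaling function:
\begin{align*}
(-1)^n\,\EE\bigl[S_n(\tfrac t{2h})\cdot S_0(0)\bigr]\longrightarrow\EE\bigl[u(t,x)\cdot u(0,0)\bigr]\qtq{as}h\to0,\ hn\to x .
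\end{align*}
For general $U$, neither the chain nor its limit is expected to be integrable.

When $U=0$, the spin is conserved and $\frac12\Gamma(t,0)$ is the net spin that has crossed the origin. Ordinary diffusion, a possibility discussed in \cite{BS}, would make this of size $t^{1/4}$. For the quantum sigma model, De Nardis, Medenjak, Karrasch, and Ilievski \cite{DMKI} argued instead for the Kardar--Parisi--Zhang exponents \cite{KPZ}, which give $t^{1/3}$. We prove the corresponding lower bound in the classical setting.

\begin{theorem}\label{T:KPZ}
Let $U=0$. There are absolute constants $c,t_0>0$ so that for all $t\geq t_0$,
\begin{align*}
\liminf_{h\to0}\PP\bigl(|\Gamma^h(t,0)|>c\,t^{1/3}\bigr)\geq\PP\bigl(|\Gamma(t,0)|>c\,t^{1/3}\bigr)\geq\tfrac1{16}.
\end{align*}
\end{theorem}

We do not prove a matching upper bound, and we make no claim about the limit $t\to\infty$ at fixed temperature.

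\subsection{Outline of the proof}
As in \cite{KOVW}, we combine compactness with a uniqueness theorem. The first task is to find a formulation of \eqref{WM} that has unique solutions and also survives locally uniform limits.

For $U=0$, the equation has a zero-curvature representation with a spectral parameter $\lambda$; see \cite{P,ZM}. The associated frame $F(t,x;\lambda)$ can be recovered from the initial data by a loop group factorization. This is the nonlinear d'Alembert formula, which goes back to Krichever \cite{K}; see also \cite{TU}. In the Grassmannian language of \cite{PS}, it says that two projections $\Pi_\pm(F)$ are constant along the two families of characteristics. In Section~\ref{S:2}, we observe that these projections control $F$ in a Lipschitz manner and that a potential only adds a Lipschitz source term. Uniqueness among merely continuous frames then follows from Gronwall's inequality.

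The main work is to derive these transport equations from the chain. Section~\ref{S:3} collects estimates at a fixed time, which hold at every time by stationarity. In Section~\ref{S:4}, we build a lattice connection whose curvature is cubic in the bond variables. This is not quite enough. Each cubic term has size $h^{3/2}$; summing over $h^{-1}$ sites with square-root cancellation and integrating over a time $h^{-1}$ leaves an error of order one.

This error vanishes for two separate reasons. Its third Wiener chaos component is nonresonant for the lattice dispersion relation, outside a null set of frequencies. Its first chaos component would be resonant, but a reflection symmetry forces it to vanish at the two relevant frequencies. Both are proved in Lemma~\ref{L:nonres}.

We prove precompactness in Section~\ref{S:5} and Theorem~\ref{T:main} in Section~\ref{S:6}. In Section~\ref{S:7}, we obtain Theorem~\ref{T:KPZ} from the fact that dilating $\lambda$ acts, in law, as a Lorentz boost. This plays the part that Galilean invariance plays in \cite{KPZ}.

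\section{Preliminaries}\label{S:2}

We identify $\R^3$ with the imaginary quaternions $\mathfrak{su}(2)$ and $\C^3$ with $\mathfrak{sl}(2,\C)$. Thus $ab=-a\cdot b+a\times b$ and $[a,b]=2a\times b$. We write $\Ad(F)a=FaF^{-1}$ and $|F|^2=\frac12\tr F^*F$. If $\det F=1$, then $|F^{-1}|=|F|\geq1$ and $|F^{-1}-1|=|F-1|$.

For $\lambda\in\C^*=\C\setminus\{0\}$, put
\begin{align}\label{alpha}
\alpha=\tfrac14(\lambda+\lambda^{-1}-2),\quad\sigma=\tfrac14(\lambda^{-1}-\lambda),\qtq{so}
\alpha+\alpha^2=\sigma^2,\quad\alpha\mp\sigma=\tfrac12(\lambda^{\pm1}-1).
\end{align}
Let $\cG$ be the group of holomorphic maps $F:\C^*\to SL(2,\C)$ with $F(1)=1$, with the topology of locally uniform convergence. We write $\|F\|$ for the $H^1$ norm of $F$ on the unit circle.

\subsection{Frame solutions}
Let $\cH$ be the Hilbert space of $\C^2$-valued $H^1$ functions on the unit circle. Let $\cH_\pm$ be the subspaces with Fourier support in $\pm n\geq0$, and let $p_\pm$ be the orthogonal projections onto them. As $H^1$ is an algebra, matrix-valued $H^1$ functions act boundedly on $\cH$. For invertible $F$, the orthogonal projection onto $F\cH_\pm$ is
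\begin{align*}
\Pi_\pm(F)=Fp_\pm\bigl(p_\pm F^\dagger Fp_\pm\bigr)^{-1}p_\pm F^\dagger ,
\end{align*}
where $\dagger$ is the adjoint in $\cH$ and the inverse is taken on $\cH_\pm$. This formula shows that $\Pi_\pm$ is smooth, and that on $\cG$ each of its derivatives is bounded by a power of $\|F\|$. We write
\begin{align*}
D\Pi_\pm(F)[Y]:=\tfrac d{d\eps}\big|_{\eps=0}\Pi_\pm(Fe^{\eps Y}).
\end{align*}
If $Y$ is a polynomial in $\lambda^{\pm1}$, then $e^{\eps Y}\cH_\pm=\cH_\pm$. Hence
\begin{align}\label{null}
D\Pi_\pm(F)\bigl[(\lambda^{\pm1}-1)v\bigr]=0\qtq{for all}v\in\R^3 .
\end{align}

\begin{lemma}\label{L:Lip}
If $F,F'\in\cG$ and $\|F\|,\|F'\|\leq C$, then
\begin{align*}
\|F-F'\|\lesssim_C\|\Pi_+(F)-\Pi_+(F')\|_{\rm op}+\|\Pi_-(F)-\Pi_-(F')\|_{\rm op}.
\end{align*}
\end{lemma}

\begin{proof}
Call the right-hand side $\delta$ and let $v\in\C^2$ be a constant unit vector. As $F'v\in F'\cH_\pm$, its distance to $F\cH_\pm$ is $O(\delta)$. Thus $F^{-1}F'v$ lies within $O(\delta)$ of both $\cH_+$ and $\cH_-$, and so within $O(\delta)$ of a constant. Evaluating at $\lambda=1$ shows that this constant is $v+O(\delta)$.
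\end{proof}

\begin{definition}
A \emph{frame solution} is a pair $(u,F)\in C(\R^2;\Sp\times\cG)$ with $F(0,0)=1$ and $u(t,x)=u(0,0)F(t,x;-1)$ that satisfies
\begin{align}\label{frame}
\Pi_\pm\bigl(F(t,x\pm t)\bigr)=\Pi_\pm\bigl(F(0,x)\bigr)+\int_0^tD\Pi_\pm(F)[E](s,x\pm s)\,ds
\end{align}
for all $t,x$ and both signs, where
\begin{align}\label{E}
E(t,x):=\sigma\int_0^x\Ad\bigl(F(t,x)^{-1}F(t,y)\bigr)f(u(t,y))\,dy .
\end{align}
\end{definition}

Smooth data for \eqref{WM} lead to global smooth solutions, because $|u_t\pm u_x|$ changes along characteristics at a rate of at most $\sup|\nabla U|$.

\begin{lemma}\label{L:smooth}
Let $u$ be a smooth solution of \eqref{WM}, and set $a=u\times u_x$ and $m=u_t\times u$. Define $F$ by $F(0,0)=1$, by $F_t=-F(\alpha m+\sigma a)$ on the line $x=0$, and by $F_x=F(\alpha a+\sigma m)$ everywhere. Then $(u,F)$ is a frame solution.
\end{lemma}

\begin{proof}
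Put $X=\alpha a+\sigma m$ and $M=-\alpha m-\sigma a$. We have $a_t+m_x=2a\times m$ identically, while \eqref{WM} reads $m_t+a_x=f(u)$. By \eqref{alpha},
\begin{align*}
X_t-M_x+[M,X]=2(\alpha+\alpha^2-\sigma^2)\,a\times m+\sigma f(u)=\sigma f(u).
\end{align*}
It follows that $F_t=F(M+E)$ with $E$ as in \eqref{E}. Since $M\pm X=\frac12(\lambda^{\pm1}-1)(\pm a-m)$, we obtain \eqref{frame} from \eqref{null}. Finally, at $\lambda=-1$ we have $X=u^{-1}u_x$ and $M=u^{-1}u_t$.
\end{proof}

\begin{proposition}\label{P:unique}
Let $(u,F)$ and $(u^j,F^j)$ be frame solutions with $(u^j,F^j)|_{t=0}\to(u,F)|_{t=0}$ in $C(\R)$. Then $\|F^j-F\|+|u^j-u|\to0$ locally uniformly on $\R^2$. In particular, a frame solution is determined by its initial data and is a Borel function of them.
\end{proposition}

\begin{proof}
Fix $R$ and let $d(t)=\sup\{\|F^j(t,x)-F(t,x)\|:|x|\leq R-|t|\}$. For a point of the diamond $|t|+|x|\leq R$, the formulas \eqref{frame} and \eqref{E} involve only points of this diamond. As long as $d\leq1$, Lemma~\ref{L:Lip} therefore gives
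\begin{align*}
d(t)\lesssim d(0)+|u^j(0,0)-u(0,0)|+\Bigl|\int_0^td(s)\,ds\Bigr|,
\end{align*}
with a constant depending on $F$ and $R$. Gronwall's inequality and a continuity argument prove the first claim. Frame solutions form a closed subset of a Polish space, on which restriction to $t=0$ is continuous and injective. Its inverse is Borel by the Lusin--Souslin theorem.
\end{proof}

\subsection{The initial frame}\label{S:data}
Let $\mu^0$ denote $\mu$ in the case $U=0$. Take independent two-sided standard Brownian motions $B^1,B^2$ in the plane $e_3^\perp$ and an independent Haar distributed $P_0\in SU(2)$. Solve the Stratonovich equation
\begin{align}\label{P}
dP^\lambda=P^\lambda\circ\bigl[(\alpha+\tfrac12)\,dB^1+\sigma\,dB^2\bigr],\qquad P^\lambda(0)=P_0 ,
\end{align}
and set $u=\Ad(P^1)e_3$, $dA=\Ad(P^1)\circ dB^1$, and $d\Gamma=\Ad(P^1)\circ dB^2$, with $A(0)=\Gamma(0)=0$. Then $(u,\Gamma)$ has law $\mu^0$, $P^1$ is a parallel frame along $u$, and $dA=u\times\circ\,du$. The \emph{initial frame} $F=P^\lambda(P^1)^{-1}$ solves
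\begin{align}\label{SDE}
dF=F\circ(\alpha\,dA+\sigma\,d\Gamma),\qquad F(0)=1,
\end{align}
and so is almost surely a function of $(u,\Gamma)$.

For general $U$, we normalize surface measure to have mass one and $\psi$ to have $L^2$ norm one, and let $e_0$ be the ground state energy. On $[-R,R]$, the measure $\mu$ has the bounded density
\begin{align}\label{dens}
\psi(u(-R))\,\psi(u(R))\exp\Bigl\{-\int_{-R}^R[U(u)-e_0]\,dx\Bigr\}
\end{align}
with respect to $\mu^0$. We reweight the construction above accordingly.

Now replace $B^1,B^2$ by their convolutions with a smooth compactly supported approximate identity. The same formulas give smooth data $u^\eps$, $m^\eps=(\Gamma^\eps)'$, $u^\eps_t=u^\eps\times m^\eps$, together with their frame $F^\eps$. By the Wong--Zakai theorem in its rough path form \cite{FV}, applied to \eqref{P} locally uniformly in $\lambda$,
\begin{align}\label{WZ}
(u^\eps,F^\eps)\to(u,F)\quad\text{in probability in $C(\R;\Sp\times\cG)$.}
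\end{align}

\section{Estimates in equilibrium}\label{S:3}

Let $\mu_h^0$ denote $\mu_h$ in the case $U=0$. Under this measure, $S_n$ is a stationary Markov chain with a rotation invariant kernel. Let $\cF_n$ be the $\sigma$-algebra generated by $\{S_j:j\leq n\}$. Our bond variables are
\begin{align*}
a_n:=u_n\times u_{n+1}=-S_n\times S_{n+1}\qtq{and}m_n:=S_n+S_{n+1}.
\end{align*}
We write $O_k$ for a quantity bounded by a multiple of $\sum|m_j|^k$, where the sum runs over boundedly many bonds near the site in question. For example,
\begin{align}\label{ma}
m_n=(-1)^nu_n\times a_n+O_2 .
\end{align}
The variables $|m_n|^2$ are independent, with density proportional to $\exp\{-V(\frac s2-1)/h\}$ on $[0,4]$. By \eqref{V} and Laplace's method, given $\cF_n$, the vector $h^{-1/2}a_n$ converges with all moments to a standard Gaussian in $u_n^\perp$.

\begin{lemma}\label{L:dens}
Let $N=\lceil R/h\rceil$. On the sites $|n|\leq N$, the density of $\mu_h$ with respect to $\mu_h^0$ is
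\begin{align*}
(1+O(h))\,\psi_h(u_{-N})\,\psi_h(u_N)\exp\Bigl\{-h\sum_{|n|<N}[U(u_n)-e_h]\Bigr\},
\end{align*}
where $e_h\to e_0$, $\psi_h\to\psi$ in $L^2$, and $\sup\psi_h\lesssim1$.
\end{lemma}

\begin{proof}
Let $\cK$ be the transition operator of $u_n$ under $\mu_h^0$. The formula holds with $\psi_h>0$ the $L^2$-normalized Perron--Frobenius solution of $\cK\psi_h=e^{h(U-e_h)}\psi_h$. Integrating this equation gives $|e_h|\leq\sup|U|$, and so $h^{-1}(1-\cK)\psi_h$ is bounded in $L^2$.

On spherical harmonics of degree $l$, the operator $\cK$ acts as $k_l=\EE\,\mathrm P_l(u_0\cdot u_1)$, where $\mathrm P_l$ is the Legendre polynomial. Since $1-\mathrm P_l(\cos\theta)\gtrsim\min(l^2\theta^2,1)$ for $0\leq\theta\leq\frac\pi2$, we have
\begin{align*}
h^{-1}(1-k_l)\gtrsim\min(l^2,h^{-1})\qtq{and}h^{-1}(1-k_l)\to\tfrac12l(l+1).
\end{align*}
With $\omega_l=1+\min(l^2,h^{-1})$, the components $\psi_{h,l}$ of $\psi_h$ thus obey $\sum\omega_l^2\|\psi_{h,l}\|_{L^2}^2\lesssim1$. Hence every sequence $h\to0$ has a subsequence along which $\psi_h$ converges in $L^2$ to a nonnegative eigenfunction of $-\frac12\Delta+U$, with eigenvalue $\lim e_h$. This must be $\psi$.

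The kernel of $\cK$ has squared $L^2$ norm $\sum(2l+1)k_l^2\lesssim h^{-1}$. By Cauchy--Schwarz,
\begin{equation*}
\sup\psi_h\lesssim\sup\cK\psi_h\leq\sum_l(2l+1)^{\frac12}|k_l|\,\|\psi_{h,l}\|_{L^2}\lesssim\Bigl(\sum_l(2l+1)k_l^2\omega_l^{-2}\Bigr)^{\frac12}\lesssim1.\qedhere
\end{equation*}
\end{proof}

From now on, sites are confined to $|n|\leq R/h$ and $\lambda$ to a compact set $\Lambda\subset\C^*$. Both $R$ and $\Lambda$ are arbitrary, and constants may depend on them. For a random quantity, $O(h^\gamma)$ means a bound in $L^p$ for every $p<\infty$.

We will use two principles without further comment. First, for quantities holomorphic in $\lambda$, the mean value property upgrades bounds at each fixed $\lambda$ to bounds on the supremum over $\Lambda$, and so on $\|\cdot\|$. Second, by Lemma~\ref{L:dens} and stationarity, moment bounds proved under $\mu_h^0$ hold for the solution of \eqref{AF} at every time. In the next two lemmas, expectations are taken under $\mu_h^0$.

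\subsection{Sums of local functions}
A \emph{local function of order $k$} is a smooth, rotation equivariant, $\C^3$-valued function $g(S_{-w},\dots,S_w)$ with $g=O_k$. It may depend holomorphically on $\lambda$, but not on $h$. We write $g_n=g(S_{n-w},\dots,S_{n+w})$. By equivariance,
\begin{align}\label{mean}
\EE[g_n|\cF_{n-w}]=\gamma S_{n-w}\qtq{with}|\gamma|\lesssim h^{\lceil k/2\rceil},
\end{align}
where the number $\gamma=\EE[g\cdot S_{-w}]$ does not depend on $n$. To see the gain for odd $k$, note that $g\cdot S_{-w}$ is invariant under rotation by $\pi$ about $S_{-w}$. Its Taylor expansion about the N\'eel configuration therefore has no terms of odd degree.

The transfer matrices of the chain are defined by
\begin{align*}
X_n:=\alpha a_n+\sigma m_n,\qquad L_n:=e^{X_n},\qquad T_{j,n}:=L_j\cdots L_{n-1}=:T_{n,j}^{-1}\quad(j\leq n).
\end{align*}

\begin{lemma}\label{L:basic}
Let $I$ be an interval of $\ell$ sites and let $2\leq p<\infty$.
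\begin{enumerate}
\item[(a)] $\|T_{j,n}-1\|_{L^p}\lesssim(h|n-j|)^{1/2}$.
\item[(b)] If $g$ has order one, then $\|\sum_IT_{0,n}g_n\|_{L^p}+\|\sum_IT_{0,n}g_nT_{0,n}^*\|_{L^p}\lesssim(h\ell)^{1/2}$.
\item[(c)] If $g$ has order two, then $\|\sum_Ig_n\|_{L^p}\lesssim h\ell^{1/2}+h^{3/2}\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\cF_n$, the matrix $L_n-1$ has size $O(h^{1/2})$ and mean $O(h)$. Part (a) follows from the inequalities of Burkholder and Gronwall.

For (b), we use (a) to replace the base point $0$ by a site $n_0$ well to the left of $I$. By \eqref{mean},
\begin{align*}
T_{n_0,n}g_n=T_{n_0,n-w}\bigl(g_n-\EE[g_n|\cF_{n-w}]\bigr)+O(h).
\end{align*}
Along each residue class modulo $2w$, the first terms are martingale differences, and Burkholder's inequality applies. The second sum is treated in the same way.

For (c), the centered terms contribute $h\ell^{1/2}$ by the same argument. The conditional means contribute $\gamma\sum_IS_{n-w}$, and pairing consecutive spins bounds this by $h(1+\ell h^{1/2})$.
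\end{proof}

For functions of order three we need a more precise estimate. Define
\begin{align*}
\cS_n[g]:=\sum_{j=0}^{n-1}\Ad(T_{n,j})g_j\qtq{and}
\sn g^2:=\limsup_{\ell\to\infty}\ \limsup_{h\to0}\ \frac1{2\ell h^3}\,\EE\Bigl|\sum_{j=0}^{2\ell-1}g_j\Bigr|^2 .
\end{align*}

\begin{lemma}\label{L:cubic}
If $g$ has order three, then $\cS_n[g]=O(h)$. Moreover, for each $\lambda\in\Lambda$,
\begin{align*}
\limsup_{h\to0}\ h^{-1}\sup_{|n|\leq R/h}\|\cS_n[g]\|_{L^{3/2}}\leq C\,\sn g,
\end{align*}
where $C$ does not depend on $g$.
\end{lemma}

\begin{proof}
Let $n_0=-\lceil R/h\rceil-w$ and $Z_n=\sum_{n_0+w\leq j<n}\Ad(T_{n_0,j})g_j$. Then $\cS_n[g]=\Ad(T_{n,n_0})(Z_n-Z_0)$. By H\"older's inequality and Lemma~\ref{L:basic}(a), it suffices to prove both claims for $Z_n$, with $L^2$ in place of $L^{3/2}$.

The function $\Ad(T_{j-w,j})g_j$ is again local of order three. By \eqref{mean}, it equals $d_j+\gamma S_{j-w}$ with $\EE[d_j|\cF_{j-w}]=0$ and $|\gamma|\lesssim h^2$. Since $S_j+\Ad(L_j)S_{j+1}=O_1$, pairing consecutive terms shows that those containing $\gamma$ contribute $O(h^{3/2})$ to $Z_n$.

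Now fix $\ell\geq w$, let $n_i=n_0+2\ell i$, and set
\begin{align*}
D_i=\sum_{n_i\leq j<n_{i+1}}\Ad(T_{n_i,j})\,d_{j+w}=\sum_{n_i\leq j<n_{i+1}}g_{j+w}+O(h^2).
\end{align*}
Discarding an incomplete block, we have $Z_n=\sum_i\Ad(T_{n_0,n_i})D_i+O(h^{3/2})$. Each $D_i$ is $\cF_{n_{i+2}}$-measurable and has mean zero given $\cF_{n_i}$. Thus the sums over even and odd $i$ are martingales, and Burkholder's inequality gives $Z_n=O(h)$.

By equivariance, $\EE[|D_i|^2|\cF_{n_i}]$ is deterministic. Consequently,
\begin{align*}
\EE|Z_n|^2\leq\frac{C}{h\ell}\,\EE\Bigl|\sum_{j=0}^{2\ell-1}g_j\Bigr|^2+o(h^2),
\end{align*}
where $C$ comes only from Lemma~\ref{L:basic}(a) and $R$. We send $h\to0$ and then $\ell\to\infty$.
\end{proof}

\subsection{Convergence of the initial data}
Let $F^h(0,h(n+\theta)):=T_{0,n}e^{\theta X_n}$ for $0\leq\theta\leq1$.

\begin{proposition}\label{P:data}
Under $\mu_h$, the pair $(u^h,F^h)|_{t=0}$ converges in law in $C(\R;\R^3\times\cG)$ to the pair $(u,F)$ of Section~\ref{S:data}.
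\end{proposition}

\begin{proof}
By Lemma~\ref{L:dens} and \eqref{dens}, we may assume $U=0$. Tightness of $F^h$ follows from Lemma~\ref{L:basic}(a) and the theorems of Kolmogorov and Montel.

To identify the limit, we consider the Markov chain $(u_n,T_{n_0,n})$ at finitely many values of $\lambda$, two steps at a time. Condition on $\cF_n$. Both $a_n+a_{n+1}$ and $m_n+m_{n+1}$ have mean $o(h)$ and covariance $2h(1-u_n\otimes u_n)+o(h)$. Their cross covariance is $o(h)$, because of the alternating sign in \eqref{ma}. Moreover,
\begin{align*}
u_{n+2}-u_n&=(a_n+a_{n+1})\times u_n+O_2&&\text{has mean }-2hu_n+o(h),\\
L_nL_{n+1}-1&=X_n+X_{n+1}+O_2&&\text{has mean }-2h(\alpha^2+\sigma^2)+o(h).
\end{align*}
Fourth moments are $O(h^2)$. By the diffusion approximation theorem \cite[Section~7.4]{EK}, the chain converges to the solution of
\begin{align*}
du=dA\times u-u\,dx,\qquad dF=F(\alpha\,dA+\sigma\,d\Gamma)-(\alpha^2+\sigma^2)F\,dx,
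\end{align*}
where $A$ and $\Gamma$ are orthogonal martingales, each with covariation $(1-u\otimes u)\,dx$. This is the It\^o form of the system in Section~\ref{S:data}.
\end{proof}

\section{An almost flat connection}\label{S:4}

Let $\cL$ denote differentiation along the flow \eqref{AF} with $U=0$. This vector field vanishes on N\'eel configurations, so $\cL$ preserves the class of local functions of order $k$. Define
\begin{gather*}
b_n:=S_n\times(J_n-J_{n-1}),\qquad K_n:=J_{n-1}+J_n,\\
Q_n:=\sigma^2(a_{n-1}\times m_n+m_{n-1}\times a_n)+\alpha\sigma(a_{n-1}\times a_n+m_{n-1}\times m_n).
\end{gather*}
The time component of our connection and its curvature are
\begin{align*}
M_n:=\alpha b_n+\sigma K_n+Q_n\qtq{and}r_n:=(\cL L_n)L_n^{-1}+M_n-\Ad(L_n)M_{n+1}.
\end{align*}
As $V'(-1)=1$, we have
\begin{align}\label{bK}
b_n=-(m_{n-1}+m_n)+O_2\qtq{and}K_n=-(a_{n-1}+a_n)+O_2 .
\end{align}
By \eqref{alpha}, there is therefore a local function $q$ of order two with
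\begin{align}\label{chiral}
M_n\pm(X_{n-1}+X_n)=\tfrac12(\lambda^{\pm1}-1)\bigl[\pm(a_{n-1}+a_n)-(m_{n-1}+m_n)\bigr]+q_n .
\end{align}

\begin{lemma}\label{L:curv}
The curvature $r$ is a local function of order three.
\end{lemma}

\begin{proof}
Write $\partial g_n=g_{n+1}-g_n$ and $\tilde g_n=g_n+g_{n+1}$. From \eqref{AF} and $\cL u_n=b_n\times u_n$, we obtain the exact identities
\begin{align}\label{exact}
\cL m_n=\partial K_n\qtq{and}\cL a_n=(u_n\cdot u_{n+1})\,\partial b_n-a_n\times\tilde b_n .
\end{align}
In particular, $\cL X=\partial M+O_2$. Expanding the exponentials and using $\alpha+\alpha^2=\sigma^2$,
\begin{align*}
r&=\cL X-\partial M-X\times\tilde M+O_3\\
&=-\sigma^2\bigl(a\times\tilde b+m\times\tilde K\bigr)-\alpha\sigma\bigl(a\times\tilde K+m\times\tilde b\bigr)-\partial Q+O_3 .
\end{align*}
By \eqref{bK}, up to errors $O_3$,
\begin{align*}
-\bigl(a\times\tilde b+m\times\tilde K\bigr)_n&=a_n\times(m_{n-1}+m_{n+1})+m_n\times(a_{n-1}+a_{n+1}),\\
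-\bigl(a\times\tilde K+m\times\tilde b\bigr)_n&=a_n\times(a_{n-1}+a_{n+1})+m_n\times(m_{n-1}+m_{n+1}).
\end{align*}
These are exactly the coefficients of $\sigma^2$ and $\alpha\sigma$ in $\partial Q_n$.
\end{proof}

The next lemma shows that the curvature is nearly a time derivative. Approximating a local function by the range of the generator in a variance seminorm is familiar from the Boltzmann--Gibbs principle and Varadhan's nongradient method for stochastic systems; see \cite{KL}. Here the mechanism is dispersion.

\begin{lemma}\label{L:nonres}
For each $\lambda$, the quantity $\sn{(1+\frac1{36}\cL^2)^Nr}$ decreases to zero as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\zeta_j$ be the projection of $a_j+m_j$ onto $u_0^\perp$. By \eqref{ma}, on any finite window, $u_0$ and the $\zeta_j$ form coordinates near the N\'eel configurations. Given $u_0$, the vectors $h^{-1/2}\zeta_j$ converge with all moments to independent, identically distributed, isotropic Gaussians in this plane.

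If $g$ has order three, then $g_n=g_n^{[3]}(\zeta)+O_4$, where $g^{[3]}_n$ is a homogeneous cubic polynomial and $g^{[3]}_{n+2}(\zeta)=g^{[3]}_n(\zeta_{\cdot+2})$. Decompose $g_0^{[3]}+g_1^{[3]}$ into its third and first Wiener chaos components, with finitely supported symmetric kernels $G_3$ and $G_1$. Summing covariances over even translations gives
\begin{align}\label{var}
\sn g^2=c_3\int_{\theta_1+\theta_2+\theta_3\in\{0,\pi\}}|\widehat G_3(\theta)|^2+c_1\bigl(|\widehat G_1(0)|^2+|\widehat G_1(\pi)|^2\bigr).
\end{align}
Here $c_1,c_3>0$ are absolute constants and the integral is over a pair of two-dimensional tori in $(\R/2\pi\Z)^3$.

By \eqref{bK} and \eqref{exact}, we have $\cL\zeta_j=\zeta_{j-1}-\zeta_{j+1}+O_2$, while $\cL u_0=O_1$. Thus $\cL$ acts on cubic parts as differentiation along the linear flow $\dot\zeta_j=\zeta_{j-1}-\zeta_{j+1}$. This flow is orthogonal, so it respects the chaos decomposition. It follows that $1+\frac1{36}\cL^2$ leaves $\widehat G_1(0)$ and $\widehat G_1(\pi)$ unchanged and multiplies $\widehat G_3$ by
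\begin{align*}
1-\tfrac19(\sin\theta_1+\sin\theta_2+\sin\theta_3)^2\in[0,1].
\end{align*}
On each of the two tori, the sum of sines is real analytic and not identically zero. So this factor is less than one almost everywhere. By dominated convergence, it remains to show that $\widehat G_1(0)=\widehat G_1(\pi)=0$ when $g=r$.

Consider the involution $(\Theta S)_j=-S_{1-j}$. It reverses time: $\cL(g\circ\Theta)=-(\cL g)\circ\Theta$. Directly from the definitions,
\begin{align*}
a_j\circ\Theta=-a_{-j},\qquad m_j\circ\Theta=-m_{-j},\qquad M_j\circ\Theta=-M_{1-j}.
\end{align*}
Hence $L_0\circ\Theta=L_0^{-1}$ and
\begin{align*}
r_0\circ\Theta=L_0^{-1}\cL L_0-M_1+\Ad(L_0^{-1})M_0=\Ad(L_0^{-1})r_0=r_0+O_4 .
\end{align*}
Since $u_0\circ\Theta=u_1=u_0+O_1$, the polynomial $r_0^{[3]}$ is invariant under $\zeta_j\mapsto-\zeta_{-j}$. This map preserves the Gaussian measure, so the first chaos kernel of $r_0^{[3]}$ is odd about $j=0$. By translation, that of $r_1^{[3]}$ is odd about $j=1$. The Fourier transform of a sequence that is odd about an integer vanishes at $0$ and at $\pi$.
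\end{proof}

We now return to the full equation \eqref{AF} with data of law $\mu_h$, and use a dot for $\frac d{d\tau}$. Define $F_n(\tau)\in\cG$ by
\begin{align*}
\dot F_0=F_0M_0,\qquad F_0(0)=1,\qquad F_n=F_0T_{0,n},
\end{align*}
and set $F^h(2h\tau,h(n+\theta)):=F_n(\tau)e^{\theta X_n(\tau)}$ for $0\leq\theta\leq1$. At $\lambda=1$, both $\alpha$ and $Q_n$ vanish to second order, while $\sigma'=-\frac12$. Comparing with \eqref{fields}, we find
\begin{align}\label{Sym}
\Gamma^h=-2\,\partial_\lambda F^h\big|_{\lambda=1}.
\end{align}
We extend $f$ smoothly to $\R^3$ and define $E^h$ from $(u^h,F^h)$ by \eqref{E}.

\begin{proposition}\label{P:Lax}
We have $\dot F_n=F_n(M_n+E_n)$, where $E_n=O(h)$ and
\begin{align}\label{En}
E_n=\cS_n[r]+2hE^h(2h\tau,hn)+O(h^{3/2}).
\end{align}
Moreover, for each $\eps>0$ there are $Y_n=O(h)$ so that, for all sufficiently small $h$,
\begin{align}\label{corr}
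\sup_{\tau}\sup_{|n|\leq R/h}\ \Bigl\|\,\sup_{\Lambda}\bigl|\cS_n[r]+\dot Y_n\bigr|\,\Bigr\|_{L^{3/2}}\leq\eps h .
\end{align}
\end{proposition}

\begin{proof}
We have $E_0=0$, and differentiating $F_{n+1}=F_nL_n$ gives
\begin{align*}
\Ad(L_n)E_{n+1}=E_n+r_n+(\dot L_n-\cL L_n)L_n^{-1}.
\end{align*}
The last term comes from the anisotropy. It equals
\begin{align*}
h^2\bigl[2\sigma f(u_n)-2\alpha\,S_n\times f(u_n)+O_1\bigr].
\end{align*}
Solving the recursion amounts to applying $\cS_n$. The terms $S_n\times f(u_n)$ cancel in consecutive pairs up to $O_1$, and all the $O_1$ terms together contribute $O(h^{3/2})$. The terms $2h^2\sigma f(u_n)$ give a Riemann sum for $2hE^h$, with error $O(h^{3/2})$. This proves \eqref{En}. The bound $E_n=O(h)$ now follows from Lemmas~\ref{L:basic}(a), \ref{L:cubic}, and~\ref{L:curv}.

Define the polynomial $\pi_N$ by $1+z\pi_N(z)=(1+\frac1{36}z^2)^N$. Then $\chi=\pi_N(\cL)r$ is local of order three, so
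\begin{align*}
Y_n:=\cS_n[\chi]=\sum_{j=0}^{n-1}\Ad(F_n^{-1}F_j)\chi_j=O(h).
\end{align*}
Differentiating, and using $\dot\chi=\cL\chi+h^2O_2$ and $E_j=O(h)$,
\begin{align*}
\dot Y_n=\cS_n\bigl[\dot\chi+[M+E,\chi]\bigr]-[M_n+E_n,Y_n]=\cS_n\bigl[\cL\chi+[M,\chi]\bigr]+O(h^{3/2}).
\end{align*}
Thus $\cS_n[r]+\dot Y_n=\cS_n[g]+O(h^{3/2})$ with $g=(1+\frac1{36}\cL^2)^Nr+[M,\chi]$. The commutator has order four and does not affect $\sn g$. By the mean value property, Lemma~\ref{L:cubic}, and Fatou's lemma,
\begin{align*}
\limsup_{h\to0}h^{-1}\,\text{LHS}\eqref{corr}\lesssim\int_{\Lambda'}\sn{(1+\tfrac1{36}\cL^2)^Nr}\,d^2\lambda,
\end{align*}
where $\Lambda'$ is a compact neighborhood of $\Lambda$ and the constant is independent of $N$. By Lemma~\ref{L:nonres} and dominated convergence, the right-hand side tends to zero as $N\to\infty$.
\end{proof}

\section{Precompactness}\label{S:5}

The frame $F_0(\tau)$ depends on the whole history of the solution, and it is unitary only for real $\lambda$. We therefore begin with an a priori bound.

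\begin{lemma}\label{L:apriori}
There are random variables $\Xi=\Xi(h,R,\Lambda)\geq1$ with $\EE\log\Xi\lesssim1$ so that $\Xi^{-1}\sup_\Lambda|F_n(\tau)|=O(1)$, uniformly for $|n|,|\tau|\leq R/h$.
\end{lemma}

\begin{proof}
Let $\avg$ denote the average over $0\leq n<1/h$ and set $\mathcal N(\tau,\lambda)=\avg|F_n|^2\geq1$. As $F_0=F_nT_{0,n}^{-1}$, Cauchy--Schwarz gives
\begin{align}\label{F0}
|F_0|^2\lesssim\mathcal N\cdot\avg|T_{0,n}|^2 .
\end{align}
By Proposition~\ref{P:Lax} and Lemma~\ref{L:basic}(b), for each $\lambda$,
\begin{align*}
\bigl|\tfrac d{d\tau}\log\mathcal N\bigr|\lesssim\bigl|\avg T_{0,n}(M_n+E_n)T_{0,n}^*\bigr|\cdot\avg|T_{0,n}|^2=O(h).
\end{align*}
Hence $\EE\sup_{|\tau|\leq R/h}\log\mathcal N\lesssim1$, locally uniformly in $\lambda$. We take
\begin{align*}
\log\Xi=C\int_{\Lambda'}\sup_{|\tau|\leq R/h}\log\mathcal N\,d^2\lambda,
\end{align*}
with $\Lambda'$ a compact neighborhood of $\Lambda$ and $C$ large. Since $\log|F_0|$ is subharmonic, \eqref{F0} yields $\sup_\Lambda|F_0|\lesssim\Xi\sup_{\Lambda'}(\avg|T_{0,n}|^2)^{1/2}$. The claim follows from Lemma~\ref{L:basic}(a).
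\end{proof}

\begin{proposition}\label{P:tight}
As $h\to0$, the laws of $(u^h,F^h)$ are tight in $C(\R^2;\R^3\times\cG)$. Every limit point satisfies $|u|=1$ and $u(t,x)=u(0,0)F(t,x;-1)$.
\end{proposition}

\begin{proof}
We claim that for all $p<\infty$, on bounded subsets of $\R^2$,
\begin{align}\label{Kolm}
\bigl\|\,\Xi^{-1}\sup_\Lambda|F^h(t,x)-F^h(s,y)|\,\bigr\|_{L^p}\lesssim\bigl(|t-s|+|x-y|\bigr)^{1/2}.
\end{align}
For increments in space, this follows from Lemmas~\ref{L:basic}(a) and~\ref{L:apriori}. For $|t-s|\leq h$, it suffices to note that $M_n+E_n$ and $\dot X_n$ are $O(h^{1/2})$. Otherwise, we replace $F^h$ by the average of $F_n$ over an interval $I$ of $\ell\simeq|t-s|/h$ nearby sites, at the cost of a spatial increment. By Lemma~\ref{L:basic}(b),
\begin{align*}
\Xi^{-1}\frac d{d\tau}\,\frac1\ell\sum_IF_n=\Xi^{-1}F_0\cdot\frac1\ell\sum_IT_{0,n}(M_n+E_n)
\end{align*}
has $L^p$ norm $\lesssim(h/\ell)^{1/2}$. Integrating over a time of order $\ell$ proves \eqref{Kolm}. As $\Xi$ is tight, the theorems of Kolmogorov, Montel, and Arzel\`a--Ascoli give tightness of $F^h$.

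At $\lambda=-1$, all our frames are unitary, and
\begin{align*}
L_n=e^{-a_n}=u_n^{-1}u_{n+1}+O_3,\qquad|M_0-u_0^{-1}\dot u_0|\lesssim h^2 .
\end{align*}
Therefore $|u_n(\tau)-u_0(0)F_n(\tau;-1)|\lesssim h+h^{-1}\max_{|j|\leq R/h}|m_j(\tau)|^3$. With probability tending to one, $|m_j(\tau)|\leq h^{2/5}$ for all $|j|,|\tau|\leq R/h$. Indeed, $|\dot m_j|\lesssim1$, so it suffices to take a union bound over times in $h\Z$. Thus $u^h-u^h(0,0)F^h(\cdot\,;-1)\to0$ in probability, locally uniformly. This proves the remaining claims.
\end{proof}

\section{Convergence of the flows}\label{S:6}

\begin{proposition}\label{P:limit}
Every limit point of $(u^h,F^h)$ is almost surely a frame solution.
\end{proposition}

\begin{proof}
Only \eqref{frame} remains to be proved. Fix $t$, a test function $\varphi\in C_c^\infty(\R)$, and a sign. Write $\Pi=\Pi_\pm$ and
\begin{align*}
\varphi_n=\varphi(hn\mp2h\tau),\qquad z(\tau)=h\sum_n\varphi_n\,\Pi(F_n(\tau)).
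\end{align*}
We will show that, in probability and in operator norm,
\begin{align}\label{goal}
z(\tfrac t{2h})-z(0)-\int_0^{t/(2h)}h\sum_n\varphi_n\,D\Pi(F_n)\bigl[2hE^h(2h\tau,hn)\bigr]\,d\tau\longrightarrow0 .
\end{align}
In the limit, this is \eqref{frame} integrated against $\varphi$. Using countably many $t$ and $\varphi$, the proposition then follows by continuity.

Take $R$ large and let $\Lambda$ be a closed annulus about the unit circle. As $\Xi$ is tight, we may restrict to the event $\{\Xi\leq C\}$ for a fixed $C$. There, by Lemma~\ref{L:apriori}, every derivative of $\Pi$ at $F_n$ is $O(1)$.

Summation by parts gives
\begin{align*}
\dot z=h\sum_n\varphi_n\Bigl\{D\Pi(F_n)[M_n+E_n]\pm\bigl[\Pi(F_{n+1})-\Pi(F_{n-1})\bigr]\Bigr\}+O(h^2).
\end{align*}
Recall that $F_{n+1}=F_ne^{X_n}$ and $F_{n-1}=F_ne^{-X_{n-1}}$. By Taylor's theorem,
\begin{align*}
\Pi(F_{n+1})-\Pi(F_{n-1})=D\Pi(F_n)[X_{n-1}+X_n]+C_n-C_{n-1}+O(h^{3/2}),
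\end{align*}
where $C_n=\frac12\frac{d^2}{d\eps^2}|_{\eps=0}\Pi(F_ne^{\eps X_n})=O(h)$. After another summation by parts, the terms $C_n-C_{n-1}$ contribute $O(h^2)$. By \eqref{chiral} and \eqref{null}, the terms of size $h^{1/2}$ cancel exactly. Using \eqref{En}, we are left with
\begin{align*}
\dot z=h\sum_n\varphi_n\,D\Pi(F_n)\bigl[q_n+\cS_n[r]+2hE^h\bigr]+O(h^{3/2}).
\end{align*}
Any term that is $o(h)$ in $L^1$ is negligible in \eqref{goal}.

To treat $q_n$, we divide the sites into blocks of length $\ell\simeq h^{-1/2}$ and freeze $\varphi_nD\Pi(F_n)$ on each block. By Lemma~\ref{L:basic}(a), this costs $O(h\sqrt{h\ell}\,)$. By Lemma~\ref{L:basic}(c), the block averages of $q_n$ are $O(h\ell^{-1/2}+h^{3/2})$. The total contribution is $O(h^{5/4})$.

To treat $\cS_n[r]$, we fix $\eps>0$ and write it as $(\cS_n[r]+\dot Y_n)-\dot Y_n$. By \eqref{corr} and H\"older's inequality, the first part contributes $\lesssim\eps$ to \eqref{goal} in $L^1$, with a constant independent of $\eps$. In the second part we integrate by parts in $\tau$. The boundary terms are $O(h)$. The time derivative of $\varphi_nD\Pi(F_n)$ is $O(h^{1/2})$, so the new integrand is $O(h^{3/2})$. Sending $h\to0$ and then $\eps\to0$ proves \eqref{goal}.
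\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:tight} and~\ref{P:limit}, every sequence $h\to0$ has a subsequence along which $(u^h,F^h)$ converges in law to a frame solution $(u,F)$. By \eqref{Sym}, $\Gamma^h$ converges jointly to $\Gamma=-2\partial_\lambda F|_{\lambda=1}$. By Proposition~\ref{P:data}, $(u,\Gamma)|_{t=0}$ has law $\mu$ and determines $F|_{t=0}$ through \eqref{SDE}.

Proposition~\ref{P:unique} now shows that $(u,F)$ is a measurable function of $(u,\Gamma)|_{t=0}$. This function depends neither on the subsequence nor on $V$. This proves convergence in law and (1).

If the data converge in probability, then the solutions converge in law jointly with the limiting data, of which the limit is a function. This implies convergence in probability.

As $\mu_h$ is invariant, $\bigl(u^h(s+t,x),F^h(s,0)^{-1}F^h(s+t,x)\bigr)$ has the same law as $(u^h,F^h)$ for every $s$. The same is then true in the limit. So the shifted pair has data of law $\mu$ and is almost surely the frame solution determined by these data. This is (2).

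Finally, (3) follows from \eqref{WZ}, Lemma~\ref{L:smooth}, and Proposition~\ref{P:unique}.
\end{proof}

\section{Spin transport}\label{S:7}

In this section, $U=0$ and $(u,F)$ is the limit just constructed. Note that $F\in SU(2)$ for real $\lambda$. Points are written in the null coordinates $\xi=\frac12(t+x)$ and $\eta=\frac12(t-x)$. We call $F(p)^{-1}F(p')$ an \emph{increment} of $F$.

As $E=0$, \eqref{frame} says precisely that increments in the $\xi$ direction are entire in $\lambda$ and that increments in the $\eta$ direction are entire in $\lambda^{-1}$. By Lemma~\ref{L:Lip}, $F(p)$ is therefore determined by the values of $F$ at one point of each characteristic through $p$. This rule commutes with left multiplication by $\cG$.

In particular, the increments along an interval at a fixed time determine those in its (past and future) domain of dependence. Combining this with stationarity and with the symmetries and Markov property of $\mu^0$, we obtain the following.
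\begin{itemize}
\item[(S)] The law of $\bigl(u(p+\cdot),F(p)^{-1}F(p+\cdot)\bigr)$ does not depend on $p$. It is invariant under rotations and under $(u,F)\mapsto(-u,F)$.
\item[(I)] Given $u(p)$, the increments in the wedge $\{\xi\leq\xi_p,\ \eta\geq\eta_p\}$ are independent of those in the wedge $\{\xi\geq\xi_p,\ \eta\leq\eta_p\}$.
\end{itemize}

\begin{lemma}\label{L:ray}
Given $u(0,0)=\Ad(P_0)e_3$, the process $G(\xi)=F(\xi,0)$, $\xi\geq0$, has the law of $P^\lambda(P^1)^{-1}$, where
\begin{align}\label{ray}
dP^\lambda=\tfrac12\lambda P^\lambda\circ dB,\qquad P^\lambda(0)=P_0,
\end{align}
and $B$ is a standard Brownian motion in $e_3^\perp$. The same holds for $F(0,\eta)$ with $\lambda$ replaced by $\lambda^{-1}$, and the two processes are conditionally independent.
\end{lemma}

\begin{proof}
The conditional independence is an instance of (I). By (S) and (I), $(u,G)$ is a homogeneous Markov process along the ray. We identify it from its increments over a small step $\delta$.

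Let $T=F(\delta,-\delta)$, which is the initial frame at $x=2\delta$. Then $G_+=G(\delta)$ is entire in $\lambda$, $G_-=T^{-1}G_+$ is entire in $\lambda^{-1}$, and $G_+-G_-=(T-1)G_-$. Applying the bounded maps $\mathcal P_\pm:\sum c_n\lambda^n\mapsto\sum_{\pm n>0}c_n(\lambda^n-1)$, we get
\begin{align*}
G_\pm-1=\pm\mathcal P_\pm\bigl[(T-1)G_-\bigr].
\end{align*}
The event $\Omega=\{\|T-1\|\leq\delta^{2/5}\}$ has probability $1-O(\delta^2)$. On it, these identities give $\|G_\pm-1\|\lesssim\|T-1\|$. Then, by \eqref{SDE},
\begin{align*}
\log G(\delta)=\mathcal P_+(T-1)+O(\delta)=\tfrac12(\lambda-1)\nu+O(\delta),
\end{align*}
where $\nu=\frac12(A-\Gamma)|_{t=0,\,x=2\delta}$ and the errors are measured in $L^p$.

Given $u=u(0,0)$, the vector $\nu$ has covariance $\delta(1-u\otimes u)+o(\delta)$. The conditional mean of $\mathbf 1_\Omega\log G(\delta)$ is a constant multiple of $u$ by rotation invariance. By (S), it is also even in $u$, so it vanishes.

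We apply the diffusion approximation theorem \cite[Section~7.4]{EK} to the process sampled on $\delta\Z$, at finitely many points of the unit circle including $\lambda=-1$. It shows that $dG=\frac12(\lambda-1)G\circ d\nu$, where $\nu$ is a martingale with covariation $(1-u\otimes u)\,d\xi$. This equation is solved by $P^\lambda(P^1)^{-1}$, with $u=\Ad(P^1)e_3$ and $d\nu=\Ad(P^1)\,dB$. Values on the circle determine an element of $\cG$, so this proves the claim. The other ray is treated in the same way.
\end{proof}

For $\kappa>0$, let $F^\kappa(\lambda)=F(\kappa\lambda)F(\kappa)^{-1}$ and $\Gamma^\kappa=-2\partial_\lambda F^\kappa|_{\lambda=1}$. We claim that in the quadrant $\xi,\eta\geq0$,
\begin{align}\label{boost}
F^\kappa(\xi,\eta)\ \text{ and }\ F(\kappa^2\xi,\kappa^{-2}\eta)\ \text{ have the same law as random fields.}
\end{align}
On the two boundary rays, this follows from Lemma~\ref{L:ray} and Brownian scaling. The increments of both fields are entire in $\lambda^{\pm1}$ along characteristics, so both are the same function of their boundary values. This proves \eqref{boost}.

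\begin{proof}[Proof of Theorem~\ref{T:KPZ}]
The first inequality follows from Theorem~\ref{T:main}. For the second, let $s=t/2$, so that the quantity of interest is $\Gamma(s,s)$ in null coordinates. With $\eps>0$ to be chosen, set
\begin{align*}
\ell=\eps s^{2/3},\qquad\kappa^{-2}=1+\ell/s,\qquad p=(s,s),\qquad p'=(\kappa^{-2}s,\kappa^2s).
\end{align*}
For a point $y$ of the quadrant, define $Z^\kappa(y)=|\Gamma^\kappa(y+(\ell,0))-\Gamma^\kappa(y)|$ and $Z=Z^1$.

Since $F(y;\kappa)\in SU(2)$, property (S) and Lemma~\ref{L:ray} show that $(Z(y),Z^\kappa(y))$ has the law of
\begin{align*}
\Bigl(\,\Bigl|\int_0^\ell\Ad(P^1)\,dB\Bigr|,\ \kappa\Bigl|\int_0^\ell\Ad(P^\kappa)\,dB\Bigr|\,\Bigr).
\end{align*}
By \eqref{ray} and It\^o's formula, $\EE|P^\kappa(\xi)-P^1(\xi)|^2\lesssim(1-\kappa)^2\xi$. For $\ell\geq1$, It\^o's isometry then gives
\begin{align}\label{close}
\EE|Z^\kappa(y)-Z(y)|^2\lesssim(1-\kappa)^2\ell^2\lesssim\eps^3\ell .
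\end{align}

The segments defining $Z(p)$ and $Z(p')$ lie in opposite wedges with vertex $(s+\ell,s)$. By (I) and rotation invariance, these two variables are independent. By the martingale central limit theorem and the ergodicity of Brownian motion on $\Sp$, $\ell^{-1/2}Z$ converges in law as $\ell\to\infty$ to the length of a nondegenerate Gaussian vector. So there are absolute constants $c_1,\ell_0>0$ with
\begin{align}\label{far}
\PP\bigl(|Z(p)-Z(p')|>6c_1\sqrt\ell\,\bigr)\geq\tfrac12\qtq{for}\ell\geq\ell_0 .
\end{align}

On the other hand, we may pass from $Z(p)$ to $Z(p')$ by way of $Z(0)$, $Z^\kappa(0)$, and $Z^\kappa(p')$. This gives
\begin{align*}
|Z(p)-Z(p')|\leq{}&\sum_{y\in\{0,(\ell,0)\}}\Bigl(|\Gamma(y+p)-\Gamma(y)|+|\Gamma^\kappa(y+p')-\Gamma^\kappa(y)|\Bigr)\\
&+\sum_{y\in\{0,p'\}}|Z^\kappa(y)-Z(y)| .
\end{align*}
By (S) and \eqref{boost}, each of the four terms in the first sum has the law of $|\Gamma(s,s)|$. From \eqref{close}, \eqref{far}, and Chebyshev's inequality,
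\begin{align*}
\tfrac12\leq4\,\PP\bigl(|\Gamma(s,s)|>c_1\sqrt\ell\,\bigr)+C\eps^3 .
\end{align*}
We choose $\eps$ so that $C\eps^3\leq\frac14$, and then $t_0$ so that $\ell\geq\max(\ell_0,1)$ for all $t\geq t_0$. As $\sqrt\ell\simeq t^{1/3}$, this completes the proof.
\end{proof}

\end{document}
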